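\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[english]{babel}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\str}{\mathcal{O}}
\newcommand{\ra}{\rightarrow}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Not}[Lem]{Notation}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

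\begin{document}
\title[Undecidability of the existence of automorphisms]{The existence of automorphisms of smooth projective varieties is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that no algorithm decides whether a smooth projective variety over $\Qb$ has a non-trivial automorphism, or whether it has an automorphism of positive entropy.
\end{abstract}
\maketitle

\section{Introduction}
In this article we show that one cannot decide, from the equations of a variety over $\Qb$, whether it has an automorphism other than the identity. This answers a question recorded by Poonen \cite{PoAut, PoSam}. The closest earlier result that we know of is also due to Poonen \cite{PoAut}. He showed that one cannot decide whether a smooth projective variety has an automorphism mapping a given point into a given subvariety. In our result the input is the variety alone.

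Our varieties are blow-ups of a fixed product of twelve $K3$ surfaces. Each factor carries three involutions which preserve two smooth rational curves, and the action on these curves can be prescribed almost arbitrarily. Blowing up graphs of isomorphisms between such curves imposes equations on the automorphisms of the factors. We choose equations whose solutions are the periodic computations of a machine. The method of cutting down an automorphism group by means of its action on a rational curve comes from work of Lesieutre \cite{Les} and of Dinh and Oguiso \cite{DO}.

The precise result is the following.

\begin{Thm}\label{main} There exist a smooth projective family $(X_M)_{M\in \PGL_2}$ of simply connected varieties of dimension $24$ over $\Qb$, a computable sequence of matrices $M_n\in \SL_2(\Z)$, and a recursively enumerable, non-recursive set $\mathcal H\subset \N$, with the following properties.
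\begin{enumerate}
\item If $n\notin \mathcal H$, then $\Aut(X_{M_n})$ is trivial.
\item If $n\in \mathcal H$, then $\Aut(X_{M_n})$ is infinite cyclic and is generated by an automorphism of positive entropy.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor} Fix an integer $N\geq 24$. For each of the following properties, there is no algorithm which decides whether a given smooth projective variety $X$ of dimension $N$ over $\Qb$ has that property:
\begin{enumerate}
\item $X$ has a non-trivial automorphism;
\item $\Aut(X)$ is infinite;
\item $X$ has an automorphism of positive entropy.
\end{enumerate}
\end{Cor}

We do not know the smallest dimension in which the corollary holds. In particular we prove nothing about surfaces.

\begin{Rem} The main difficulty is that \emph{no} automorphism may survive when $n\notin\mathcal H$. The usual source of undecidability for matrix groups is Mihailova's subgroup of a product of two free groups \cite{Mih}. If one realizes it as a quotient of a free group of automorphisms, then the kernel is infinite and satisfies every condition imposed on the quotient. For this reason we work with equalizers of homomorphisms of free groups instead.
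\end{Rem}

The article is organized in the following way. Section~\ref{sdef} contains notation and the results that we quote. In Section~\ref{sK3} we construct $K3$ surfaces with a prescribed action on two rational curves, and we determine all automorphisms preserving these curves. In Section~\ref{sblow} we compute the automorphism groups of the blow-ups. In Section~\ref{squeue} we encode a Turing machine by a homomorphism $\theta$ defined on a free group of rank $513$. A single one of our surfaces only provides a free group of rank $2$, so in Section~\ref{sfac} we factor $\theta$ into steps involving two generators each. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{sproof}.

\section{Definitions and notation}\label{sdef}
Varieties are irreducible and, unless stated otherwise, defined over $\Qb\subset\C$. An algorithm receives a projective variety as a list of homogeneous equations. By the entropy of an automorphism of $X$ we mean its topological entropy on $X(\C)$. If $X$ is smooth and projective and the action on $H^2(X(\C),\R)$ has spectral radius greater than $1$, then the entropy is positive, by Yomdin's theorem \cite{Yom}.

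We will use the following three results.

\begin{Thm}[{Ravindra--Srinivas \cite[Theorem 1]{RS}}]\label{NL} Let $V\subset \Ps^n$ be a normal complex projective threefold such that $\omega_V(1)$ is globally generated. If $S$ is a very general hyperplane section, then the restriction map of class groups $\Cl(V)\ra\Cl(S)$ is an isomorphism.
\end{Thm}

\begin{Thm}[{Andr\'e \cite{And}, Maulik--Poonen \cite[Theorem 1.1]{MP}}]\label{spec} A smooth proper family over a $\Qb$-variety has a closed fiber with the same Picard number as the geometric generic fiber.
\end{Thm}

\begin{Thm}[{Neary--Woods \cite{NW}}]\label{TM} There is a deterministic Turing machine with $15$ states and two tape symbols, one of them the blank, for which the halting problem on tapes with finitely many non-blank cells is undecidable.
\end{Thm}

The number of states in Theorem~\ref{TM} only serves to obtain the dimension $24$. A larger machine would give the same results in a larger dimension.

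\begin{Not} Let $W=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=1\rangle$. The words of even length form a subgroup $F$ of index $2$, which is free on
\[ a=s_1s_2,\qquad b=s_3s_2.\]
Conjugation by $s_2$ inverts $a$ and $b$. For $\gamma\in F$ we write $|\gamma|_a$ and $|\gamma|_b$ for the exponent sums of $a$ and $b$ in $\gamma$. Put $b_i=a^iba^{-i}$ for $i\in\Z$. For $m\geq 1$ put
\[ K_m=\{\gamma\in F : |\gamma|_a\equiv 0 \bmod m\}.\]
This is a subgroup of index $m$, and it is free on $a^m,b_0,\dots,b_{m-1}$.
\end{Not}

\begin{Def} A \emph{representation} is a homomorphism $\alpha:F\ra\PGL_2(\Qb)$. It is \emph{irreducible} if $\alpha(a)$ and $\alpha(b)$ have no common fixed point on $\Ps^1$.
\end{Def}

The next lemma is classical.

\begin{Lem}\label{ext} An irreducible representation $\alpha$ extends to a homomorphism $W\ra\PGL_2(\Qb)$ such that $s_1,s_2,s_3$ are represented by a basis $L_1,L_2,L_3$ of the space of traceless $2\times 2$ matrices. If $\alpha$ is injective on $F$, then the extension is injective.
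\end{Lem}

\begin{proof} Let $A,B\in\SL_2(\Qb)$ represent $\alpha(a),\alpha(b)$, and put $L=AB-BA$. Then $\det L=2-\tr(ABA^{-1}B^{-1})$, which is non-zero because $A$ and $B$ have no common eigenvector. The matrices $L_1=AL$, $L_2=L$, $L_3=BL$ are invertible and traceless, so their squares are scalar. They are linearly independent, because $A$ and $B$ do not commute. Moreover $L_1L_2$ and $L_3L_2$ are multiples of $A$ and $B$. This gives the extension.

If an element of $W\setminus F$ lies in the kernel, then $\alpha(F)$ contains the involution $\alpha(s_2)$. This is impossible when $\alpha(F)$ is free.
\end{proof}

From now on every irreducible representation is extended to $W$ in this way.

\section{$K3$ surfaces with two invariant rational curves}\label{sK3}
In this section we show that any two irreducible representations occur together on one $K3$ surface. We use nodal surfaces of tridegree $(2,2,2)$ in $(\Ps^1)^3$. For the well-known smooth case see for example \cite{CO}.

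\begin{Not} Fix irreducible representations $\alpha$ and $\beta$. Let $L_1,L_2,L_3$ be the matrices attached to $\alpha$ by Lemma~\ref{ext}, and put
\[ Q(x_1,x_2,x_3)=\det(x_1L_1+x_2L_2+x_3L_3).\]
This is a non-degenerate quadratic form in which each $x_i^2$ has a non-zero coefficient. The conic $Q=0$ parametrizes non-zero nilpotent matrices up to scaling. We identify it with $\Ps^1$ by sending a matrix to its kernel. Define $Q'$ from $\beta$ in the same way, and put
\[ \widehat Q'=(x_1x_2x_3)^2\,Q'(x_1^{-1},x_2^{-1},x_3^{-1}).\]
Let $\mathcal P$ be the vector space spanned by the seven monomials $x_1x_2x_3$ and $x_i^2x_j$ with $i\neq j$. For $P\in\mathcal P$ let $\overline S_P\subset(\Ps^1)^3$ be the surface of tridegree $(2,2,2)$ given by
\[ Q+P+\widehat Q'=0.\]
It has nodes at $\mathbf 0=(0,0,0)$ and $\boldsymbol\infty=(\infty,\infty,\infty)$, with tangent cones $Q=0$ and $Q'=0$. Let $S_P$ be the blow-up of $\overline S_P$ at these two points. The exceptional curves are denoted by $C$ and $C'$, and both are identified with $\Ps^1$ as above. Let $H_i$ be the class of a fiber of $x_i:S_P\ra\Ps^1$.

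A \emph{monomial map} is an automorphism of $(\Ps^1)^3$ preserving the set $\{\mathbf 0,\boldsymbol\infty\}$. It has the form $x_i\mapsto c_ix_{\pi(i)}^{\epsilon}$, with $\pi$ a permutation, $c_i\neq0$ and $\epsilon=\pm1$.
\end{Not}

Rescaling the three variables by a common factor, and then rescaling the equation, turns $\lambda Q+P+\mu\widehat Q'$ with $\lambda\mu\neq 0$ into an equation with $\lambda=\mu=1$. So the general $\overline S_P$ is the general member of the linear system $\mathcal L$ spanned by $Q$, $\mathcal P$ and $\widehat Q'$.

\begin{Lem}\label{smooth} For general $P$ the surface $S_P$ is a smooth $K3$ surface.
\end{Lem}

\begin{proof} The torus orbits in $(\Ps^1)^3$ correspond to the faces of the cube $[0,2]^3$ of exponents. The only faces containing no exponent from $\mathcal P$ are the vertices and the six edges through $(0,0,0)$ or $(2,2,2)$. Hence the base locus of $\mathcal L$ lies in the six coordinate lines through $\mathbf 0$ or $\boldsymbol\infty$. On the $x_i$-axis $Q$ restricts to a non-zero multiple of $x_i^2$, which vanishes only at $\mathbf 0$. The same applies to $\widehat Q'$ on the lines through $\boldsymbol\infty$. So the base locus is $\{\mathbf 0,\boldsymbol\infty\}$, and by Bertini's theorem the two nodes are the only singular points of a general member. The resolution of a nodal surface of tridegree $(2,2,2)$ is a $K3$ surface.
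\end{proof}

On such a surface $H_i^2=0$ and $H_i\cdot H_j=2$ for $i\neq j$. The curves $C$ and $C'$ are disjoint $(-2)$-curves orthogonal to the $H_i$. Hence these five classes are independent.

\begin{Lem}\label{picard} For very general $P\in\mathcal P\otimes\C$ the surface $S_P$ has Picard number $5$.
\end{Lem}

\begin{proof} The seven monomials in $\mathcal P$ map the torus $\Gm^3$ onto a dense subset of the sextic del Pezzo surface $T\subset\Ps^6$. The product $Q\widehat Q'$ is a quadratic form $\Psi$ in these monomials. Its divisor on $T$ is $D+D'$, where $D$ and $D'$ are the pull-backs of the conics $Q=0$ and $Q'=0$ under the two contractions $T\ra\Ps^2$. These conics are smooth and avoid the coordinate points, so $D$ and $D'$ are smooth and irreducible. Their classes in $\Pic(T)\cong\Z^4$ are independent.

Consider the cone over $T$ in $\Ps^8$ whose vertex is a line, with additional coordinates $y,y'$. Let $V$ be the threefold cut out on this cone by $yy'=\Psi$. Since $T$ is arithmetically Gorenstein with $\omega_T=\str_T(-1)$, the threefold $V$ is Gorenstein with $\omega_V=\str_V(-1)$. It meets the vertex in two points. Elsewhere it is singular only at the points with $y=y'=0$ lying over $D\cap D'$. Hence $V$ has isolated singularities and is normal.

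The open subset $V^\circ=\{\Psi\neq0\}$ is a $\Gm$-bundle over $T\setminus(D\cup D')$. So $\Cl(V^\circ)$ is a quotient of $\Pic(T)/\langle D,D'\rangle$ and has rank at most $2$. The complement of $V^\circ$ consists of four prime divisors, given by $y=0$ or $y'=0$ over $D$ or $D'$. The divisor of $y/y'$ is a non-trivial relation among them. Therefore $\Cl(V)$ has rank at most $2+4-1=5$. By Theorem~\ref{NL}, a very general hyperplane section of $V$ is a smooth $K3$ surface of Picard number at most $5$.

The seven monomials, together with $y=Q$ and $y'=\widehat Q'$, define a birational map $(\Ps^1)^3\dashrightarrow V$. Indeed, the ratios of the monomials determine $(x_1:x_2:x_3)$, and $Q/(x_1x_2x_3)$ then determines the scale. Under this map $\mathcal L$ corresponds to the hyperplane sections. Since birational $K3$ surfaces are isomorphic, the lemma follows.
\end{proof}

\begin{Def} A \emph{surface of type $(\alpha,\beta)$} is a surface $S_P$ over $\Qb$ which is a smooth $K3$ surface of Picard number $5$, and such that no monomial map other than the identity preserves $\overline S_P$. Two such surfaces, possibly of different types, are \emph{equivalent} if a monomial map carries the nodal model of one to that of the other.
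\end{Def}

\begin{Lem}\label{exist} There exist infinitely many pairwise inequivalent surfaces of type $(\alpha,\beta)$.
\end{Lem}

\begin{proof} A monomial map $h$ acts on equations by substitution, followed by multiplication by $(x_1x_2x_3)^2$ if $\epsilon=-1$. This action preserves $\mathcal P$, and it preserves or exchanges the parts of degree $2$ and $4$. So $h$ carries $\overline S_P$ to $\overline S_{P'}$ if and only if there is a constant $\lambda$ with
\[ h^*(Q+\widehat Q')=\lambda(Q+\widehat Q'),\qquad h^*P'=\lambda P.\]
The first equation has only finitely many solutions $(h,\lambda)$. Indeed, once $\pi$ and $\epsilon$ are fixed, the coefficients of the $x_i^2$ and the $x_j^2x_k^2$ determine the numbers $c_i^{2\epsilon}/\lambda$ and $(c_jc_k)^{2\epsilon}/\lambda$. These determine $\lambda$ and the $c_i^2$. In particular each equivalence class contains only finitely many of the $S_P$.

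Suppose that a solution $(h,\lambda)$ satisfies $h^*P=\lambda P$ for all $P\in\mathcal P$. Then $h$ fixes the exponents of all seven monomials, so $\pi=\mathrm{id}$ and $\epsilon=1$. Moreover $c_i^2c_j=\lambda$ for all $i\neq j$, so the $c_i$ have a common value $c$ with $c^3=\lambda$. The first equation gives $c^2=\lambda$, hence $h$ is the identity.

It follows that for $P$ outside a finite union of proper subspaces no non-trivial monomial map preserves $\overline S_P$. By Lemma~\ref{smooth}, Lemma~\ref{picard} and Theorem~\ref{spec}, every non-empty Zariski open subset of $\mathcal P$ contains a $\Qb$-point $P$ for which $S_P$ is a $K3$ surface of Picard number $5$. This proves the lemma.
\end{proof}

Let $S=S_P$ be a surface of type $(\alpha,\beta)$. Its equation is quadratic in $x_i$. Exchanging the two roots defines a birational involution $\sigma_i$ of $S$, which is an automorphism because $S$ is a $K3$ surface. We let $W$ act on $S$ by $s_i\mapsto\sigma_i$.

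\begin{Lem}\label{action} The group $W$ preserves $C$ and $C'$. It acts on $C$ through $\alpha$ and on $C'$ through $\beta$.
\end{Lem}

\begin{proof} Write the equation as $f_2x_i^2+f_1x_i+f_0$, with $f_0,f_1,f_2$ independent of $x_i$. Then $\sigma_i$ replaces $x_i$ by $-x_i-f_1/f_2$. Since $f_2(\mathbf 0)\neq 0$ and $f_1(\mathbf 0)=0$, this map is regular at $\mathbf 0$ and fixes it. Its linear part is the unique non-trivial isometry of $Q$ which changes only the $i$-th coordinate.

In terms of traceless matrices this isometry is $L\mapsto -L_iLL_i^{-1}$. To see this, note that $-L_iLL_i^{-1}=L-\tr(L_iL)L_i^{-1}$ and that $L_i^{-1}$ is a multiple of $L_i$. On kernels of nilpotent matrices this map acts as $L_i$. The argument at $\boldsymbol\infty$ is the same, in the coordinates $x_i^{-1}$.
\end{proof}

\begin{Prop}\label{rigid} Let $S$ and $\tilde S$ be surfaces of types $(\alpha,\beta)$ and $(\tilde\alpha,\tilde\beta)$. Let $g:S\ra\tilde S$ be an isomorphism with $g(C\cup C')=\tilde C\cup\tilde C'$. Then $g\circ w$ is induced by a monomial map for some $w\in W$. In particular $S$ and $\tilde S$ are equivalent, and every automorphism of $S$ preserving $C\cup C'$ comes from $W$.
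\end{Prop}

\begin{proof} The general fiber of $x_i$ is a curve of bidegree $(2,2)$, hence connected. So $H_i$ is the fiber class of a genus one fibration. Suppose first that the classes $D_i=g^*\tilde H_i$ are a permutation of the $H_i$. Then $g$ matches the three fibrations, so it is induced by an automorphism of $(\Ps^1)^3$. This automorphism sends nodes to nodes, hence it is monomial. It therefore suffices to move $\{D_1,D_2,D_3\}$ to $\{H_1,H_2,H_3\}$ by an element of $W$.

Since the Picard number is $5$, the orthogonal complement $\Sigma$ of $C$ and $C'$ in $NS(S)\otimes\Q$ has basis $H_1,H_2,H_3$. It is preserved by $W$ and contains the $D_i$. Let $\{i,j,k\}=\{1,2,3\}$. The involution $\sigma_i$ fixes $H_j$ and $H_k$. It does not fix $H_i$, since otherwise it would be monomial by the first paragraph. Hence it acts on $\Sigma$ as the reflection
\begin{equation}\label{refl} H_i\mapsto -H_i+2H_j+2H_k,\qquad H_j\mapsto H_j,\qquad H_k\mapsto H_k.\end{equation}

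We claim that every fiber class $D\in\Sigma$ of a genus one fibration lies in the $W$-orbit of some $H_i$. Put $H=H_1+H_2+H_3$, and choose $D=\sum d_iH_i$ in its orbit such that the non-negative integer $D\cdot H$ is minimal. By (\ref{refl}) we have $(\sigma_i^*D-D)\cdot H=8d_i$, so all $d_i\geq0$. From $D^2=4(d_1d_2+d_1d_3+d_2d_3)=0$ we see that $D$ is proportional to some $H_i$. The two fibrations then coincide, so $D=H_i$.

Thus all $D_i$ are integral combinations of the $H_j$, and after renumbering we may assume that $D_1=H_1$. The integral combinations $D$ with $D^2=0$ and $D\cdot H_1=2$ are the classes
\[ D(n)=n(n-1)H_1+nH_2+(1-n)H_3,\qquad n\in\Z.\]
They satisfy $D(n)\cdot D(n')=2(n-n')^2$. Hence $\{D_2,D_3\}=\{D(n),D(n+1)\}$ for some $n$. The involutions $\sigma_2$ and $\sigma_3$ fix $H_1$, and they act on the index by $n\mapsto -n$ and $n\mapsto 2-n$. So we can reach the pair $\{D(0),D(1)\}=\{H_3,H_2\}$.
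\end{proof}

\begin{Lem}\label{entropy} Suppose that $\gamma\in F$ satisfies $|\gamma|_a\,|\gamma|_b>0$. Then $\gamma$ acts on $NS(S)$ with spectral radius greater than $1$.
\end{Lem}

\begin{proof} The space $\Sigma\otimes\R$ has signature $(1,2)$. By (\ref{refl}), $W$ acts on the associated hyperbolic plane as the reflection group of the ideal triangle with vertices $H_1,H_2,H_3$. In this group an element of $F$ is either hyperbolic or conjugate to a power of $s_1s_2=a$, $s_3s_2=b$ or $s_1s_3=ab^{-1}$. For these powers the product of the exponent sums is at most $0$, and this product is invariant under conjugation by $W$. Hence $\gamma$ is hyperbolic.
\end{proof}

\section{Blow-ups of products}\label{sblow}
In this section we link several surfaces into a cycle.

\begin{Not}\label{notX} Let $(\alpha_i,\beta_i)$, $1\leq i\leq 12$, be pairs of irreducible representations, with every $\alpha_i$ injective. By Lemma~\ref{exist} we can choose pairwise inequivalent surfaces $S_i$ of type $(\alpha_i,\beta_i)$. Denote their distinguished curves by $C_i$ and $C_i'$. By Lemma~\ref{action} the group $W$ acts faithfully on each $S_i$. Put $Y=S_1\times\dots\times S_{12}$, with projections $p_i$.

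Let $M\in\PGL_2(\Qb)$. Recall that all $C_i$ and $C_i'$ are identified with $\Ps^1$. For $i<12$ let $\Gamma_i\subset C_i'\times C_{i+1}$ be the diagonal, and let $\Gamma_{12}=\{(p,Mp)\}\subset C_{12}'\times C_1$. Define subvarieties of $Y$ by
\[ Z=\Gamma_1\times\Gamma_3\times\dots\times\Gamma_{11},\qquad Z'=\Gamma_2\times\Gamma_4\times\dots\times\Gamma_{12}.\]
Both are isomorphic to $(\Ps^1)^6$. They are disjoint, because $p_1(Z)=C_1'$ and $p_1(Z')=C_1$. Let $X_M$ be the blow-up of $Y$ along $Z\cup Z'$.
\end{Not}

The varieties $X_M$ are simply connected of dimension $24$, and they form a smooth projective family over $\PGL_2$.

\begin{Prop}\label{aut} The group $\Aut(X_M)$ consists of the lifts of those $(g_1,\dots,g_{12})\in W^{12}$ which satisfy
\begin{equation}\label{cycle} \beta_i(g_i)=\alpha_{i+1}(g_{i+1})\quad(1\leq i\leq 11),\qquad M\beta_{12}(g_{12})=\alpha_1(g_1)M.\end{equation}
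\end{Prop}

\begin{proof} By Lemma~\ref{action}, the equations (\ref{cycle}) hold exactly when $(g_1,\dots,g_{12})$ preserves $Z$ and $Z'$. Such an element lifts to $X_M$.

Conversely, let $g\in\Aut(X_M)$. The only effective canonical divisor of $X_M$ is $17$ times the exceptional divisor. So $g$ preserves the exceptional divisor and induces an automorphism of $Y\setminus(Z\cup Z')$. We view it as a birational map of $Y$.

The regular $2$-forms on $Y$ are spanned by the pull-backs $\omega_i$ of non-zero $2$-forms on the $S_i$. The only ones satisfying $\omega\wedge\omega=0$ are the multiples of the individual $\omega_i$. Hence $g^*\omega_i$ is a multiple of $\omega_{\pi(i)}$ for some permutation $\pi$. Comparing the kernels of these forms shows that $p_i\circ g$ is constant on the general fiber of $p_{\pi(i)}$. So $g$ is a product of rational maps $g_i:S_{\pi(i)}\dashrightarrow S_i$. These maps are birational, hence they are isomorphisms.

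Thus $g$ is an automorphism of $Y$ preserving $Z\cup Z'$. Since $p_i(Z\cup Z')=C_i\cup C_i'$, Proposition~\ref{rigid} gives $\pi(i)=i$ and $g_i\in W$ for all $i$. In particular $g_1$ preserves each of $C_1$ and $C_1'$, so $g$ preserves each of $Z$ and $Z'$.
\end{proof}

\section{Equalizers in free groups}\label{squeue}
In this section we prove the following statement.

\begin{Prop}\label{equalizer} There exist a non-trivial homomorphism $\theta:K_{512}\ra F$ with $\theta(a^{512})=1$, a computable sequence $\xi_n\in F$, and a recursively enumerable, non-recursive set $\mathcal H\subset\N$, such that the groups
\[ E_n=\{\gamma\in K_{512} : \gamma\,\xi_n=\xi_n\,\theta(\gamma)\}\]
have the following properties. If $n\notin\mathcal H$, then $E_n$ is trivial. If $n\in\mathcal H$, then $E_n$ is generated by one element $\gamma$, and $|\gamma|_a>0$ and $|\gamma|_b>0$.
\end{Prop}

The proof combines a variant of the simulation of Turing machines by tag systems, due to Cocke and Minsky \cite{CM}, with the graph that Goldstein and Turner \cite{GT} used to study equalizers.

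\begin{Rem} The proposition is a form of the undecidability of the Post correspondence problem for free groups. We recall, but have not been able to verify, that A.~Carvalho recently announced the undecidability of that problem, also using tag systems. We claim no priority for it. We give a complete proof of the form that we need.
\end{Rem}

\subsection{The machine}
Take the machine of Theorem~\ref{TM}, with tape symbols $0$ (the blank) and $1$. An \emph{instruction} is a pair consisting of a state and a scanned symbol, so there are $30$ instructions. Each instruction $i$ either halts, or writes a symbol $\epsilon_i$ and moves the head.

A \emph{configuration} is a triple $(i,p,q)$. Here $i$ is an instruction, and $p,q\geq0$ are the integers whose binary digits are the contents of the tape to the left and to the right of the head, with the nearest cell as least significant digit. If $i$ does not halt, then the next configuration is
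\[ (\nu(i,k),\,2p+\epsilon_i,\,\lfloor q/2\rfloor),\quad k=q \bmod 2,\qquad\mbox{or}\qquad (\nu(i,k),\,\lfloor p/2\rfloor,\,2q+\epsilon_i),\quad k=p\bmod 2,\]
according to whether $i$ moves right or left. Here $\nu(i,k)$ consists of the new state and the symbol $k$.

Let $(\kappa_n)_{n\in\N}$ be a computable enumeration of the configurations whose instruction does not halt. Let $\mathcal H$ be the set of $n$ such that the run starting from $\kappa_n$ halts or repeats a configuration. This set is recursively enumerable. If it were recursive, then we could decide the halting problem: for $n\notin\mathcal H$ the run does not halt, and for $n\in\mathcal H$ we follow the run until it halts or repeats. So $\mathcal H$ is not recursive.

\subsection{The homomorphism}
Put $t=a^{256}$. The group $K_{256}$ is free on $t$ and $b_0,\dots,b_{255}$. In the rest of this section all words are words in this basis, and a word is \emph{positive} if it contains no inverses. We call $b_0,\dots,b_{255}$ the \emph{symbols}. Since $8\cdot30+1\leq256$, we can choose distinct symbols
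\[ z\qquad\mbox{and}\qquad e_i,\ u_i,\ c_i,\ v_i,\ e_i',\ u_i',\ c_i',\ v_i',\]
where $i$ runs over the instructions which do not halt. Put $(U_i,V_i)=(u_i,v_it)$ if $i$ moves right, and $(U_i,V_i)=(u_it,v_i)$ if $i$ moves left. For a configuration $\kappa=(i,p,q)$ with such an $i$ put
\[ \langle\kappa\rangle=e_i\,U_i^p\,c_i\,V_i^q,\qquad\mbox{and let}\qquad \xi_n=zt^2\langle\kappa_n\rangle.\]

To each symbol $s$ and each $k\in\{0,1\}$ we attach a positive word $w(s,k)$, as in Table~\ref{tabw}. There $j=\nu(i,k)$. If $j$ halts, then the four entries for the primed symbols are replaced by the empty word. We also put $w(z,k)=zt^2$, and $w(s,k)=1$ for all unused symbols $s$.

\begin{table}[hbtp]
\[\begin{array}{c|c|c||c|c}
s & w(s,k),\ i\mbox{ moves right} & w(s,k),\ i\mbox{ moves left} & s & w(s,k)\\ \hline
e_i & e_i' & e_i' & e_i' & t^ke_j\\
u_i & (u_i')^2 & (u_i')^k & u_i' & U_j\\
c_i & (u_i')^{\epsilon_i}c_i' & c_i'(v_i')^{\epsilon_i} & c_i' & c_j\\
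v_i & (v_i')^k & (v_i')^2 & v_i' & V_j
\end{array}\]
\caption{The words $w(s,k)$}\label{tabw}
\end{table}

Define a right action of the free group $K_{256}$ on the set $\{0,1\}\times K_{256}$ by
\[ (k,y)\cdot t=(1-k,\ t^{-1}y),\qquad (k,y)\cdot s=(k,\ s^{-1}y\,w(s,k))\quad\mbox{for a symbol }s.\]
We call $k$ the \emph{phase}. The elements which preserve the phase form the subgroup $K_{512}$. It is free on $t^2=a^{512}$ and the elements $t^kst^{-k}$, with $s$ a symbol and $k\in\{0,1\}$. Define $\theta$ by
\[ \theta(t^2)=1,\qquad \theta(t^kst^{-k})=w(s,k).\]
Checking on generators gives $(0,y)\cdot\gamma=(0,\gamma^{-1}y\,\theta(\gamma))$ for all $\gamma\in K_{512}$. Hence $E_n$ is the stabilizer of $(0,\xi_n)$.

If $y\neq1$, then the \emph{forward step} from $(k,y)$ consists in acting by the first letter of the reduced word $y$. A positive word $y$ behaves as a queue: the first letter is removed, and then either the phase changes or a positive word is appended. A \emph{round} from $(k,y)$ is the sequence of forward steps which removes all letters originally in $y$.

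\begin{Lem}\label{simulate} The sequence of forward steps from $(0,\xi_n)$ is eventually periodic if and only if $n\in\mathcal H$. In that case the letters removed during one period form a positive word containing both $z$ and $t$.
\end{Lem}

\begin{proof} Let $\kappa=(i,p,q)$ be a configuration whose instruction does not halt, and let $\kappa'=(j,p',q')$ be its successor. Start from $(k,zt^{2+k}\langle\kappa\rangle)$, with $k\in\{0,1\}$. Suppose that $i$ moves right; the other case is symmetric.

Removing $zt^{2+k}$ appends $zt^2$ and brings the phase to $0$. The $q$ letters $v_i$ are later removed in the phases $0,1,0,1,\dots$, so together they append $\lfloor q/2\rfloor$ letters $v_i'$. The round therefore ends at
\[ \bigl(k',\ zt^2\,e_i'(u_i')^{p'}c_i'(v_i')^{q'}\bigr),\qquad k'=q\bmod 2,\]
and we have $j=\nu(i,k')$. In the next round all primed symbols are removed in phase $k'$. If $j$ does not halt, then this round ends at $(k',zt^{2+k'}\langle\kappa'\rangle)$. If $j$ halts, then it ends at $(k',zt^2)$, and every further round returns to this pair.

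The word $\langle\kappa\rangle$ determines $\kappa$. So the forward steps visit finitely many pairs exactly when the run halts or repeats a configuration. The last assertion holds because every round removes the letters $z$ and $t$.
\end{proof}

\subsection{The stabilizer}
It remains to see that steps other than forward steps give no further elements of $E_n$.

\begin{proof}[Proof of Proposition~\ref{equalizer}] Let $\mathcal G$ be the Schreier graph of the orbit of $(0,\xi_n)$. It has one edge from $(k,y)$ to $(k,y)\cdot r$ for every vertex $(k,y)$ and every basis element $r$. Reading labels identifies its fundamental group at $(0,\xi_n)$ with $E_n$.

The exponent sum of $z$ in $y$ is invariant under the action, so it equals $1$ at every vertex $(k,y)$ of $\mathcal G$. In particular $y$ is neither empty nor the inverse of a positive word. Therefore, if $w$ is positive, then $y$ does not cancel completely in the product $yw$. So the reduced words $y$ and $yw$ have the same first letter.

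An edge with label $r$ runs from $(k,y)$ to a vertex of the form $(k',r^{-1}yw)$, with $w$ positive and possibly empty. If $y$ starts with $r$, then so does $yw$, and $r^{-1}yw$ does not start with $r^{-1}$. If $y$ does not start with $r$, then neither does $yw$, and $r^{-1}yw$ does start with $r^{-1}$. So every edge is a forward step in exactly one of its two directions. Give it this direction. Then every vertex has exactly one outgoing edge.

An embedded circle in $\mathcal G$ has as many edges as vertices, so it is a cycle of forward steps. The forward paths from two adjacent vertices merge. Since $\mathcal G$ is connected, the same holds for any two vertices. It follows that $\mathcal G$ contains at most one circle, and that it contains one exactly when the forward path from $(0,\xi_n)$ is eventually periodic.

Now apply Lemma~\ref{simulate}. If $n\notin\mathcal H$, then $\mathcal G$ is a tree and $E_n$ is trivial. If $n\in\mathcal H$, then $E_n$ is generated by a conjugate of a positive word containing $z$ and $t$. The pair of exponent sums $(|\cdot|_a,|\cdot|_b)$ equals $(256,0)$ for $t$ and $(0,1)$ for each symbol. So both exponent sums of this generator are positive.
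\end{proof}

\section{Reduction to two generators}\label{sfac}
In this section we express $\theta$ by means of representations of $F$ itself.

\begin{Not} Put
\[ A=\mat1201,\quad B=\mat1021,\quad G=\mat0{-2}1{-2},\quad J=\mat1{-2}1{-1},\quad R=\mat0{-1}11.\]
Define representations $\rho$, $\delta$, $\chi$ and $\eta$ by
\[ \rho(a)=A,\quad \rho(b)=B,\qquad \delta(a)=J,\quad \delta(b)=A^{-1},\qquad \chi(a)=R,\quad \chi(b)=A,\]
\[ \eta(a)=\mat2111,\quad \eta(b)=\mat1112,\]
and put $\rho^G(\gamma)=G^{-1}\rho(\gamma)G$.
\end{Not}

It is classical that $\rho$ and $\eta$ are injective. Their images are the principal congruence subgroup of level $2$ and the commutator subgroup of $\PSL_2(\Z)$, both of index $6$. An injective representation is irreducible, because the stabilizer of a point of $\Ps^1$ is solvable. The representations $\delta$ and $\chi$ are irreducible as well, since the only fixed point $\infty$ of $A$ is moved by $J$ and by $R$.

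The representation $\eta$ will only be used to exclude automorphisms of finite order.

\begin{Lem}\label{torsion} The group $\Lambda=\{g\in W:\rho(g)\in\eta(W)\}$ is a subgroup of finite index in $F$.
\end{Lem}

\begin{proof} The construction in Lemma~\ref{ext} gives
\[ \rho(s_2)=\mat100{-1},\qquad \eta(s_2)=\mat01{-1}0\]
in $\PGL_2(\Qb)$. So $\eta(W)$ is a subgroup of finite index in $\PSL_2(\Z)$. The elements of $\rho(W\setminus F)$ are represented by integral matrices of determinant $-1$, and these do not lie in $\PSL_2(\Z)$. Since $\rho(F)\subset\PSL_2(\Z)$, the lemma follows.
\end{proof}

Let $d:K_2\ra F$ be the homomorphism given by
\[ d(a^2)=a,\qquad d(b_0)=b,\qquad d(b_1)=1.\]
Then $d(b_{2i})=b_i$ and $d(b_{2i+1})=1$ for all $i\in\Z$, and $d(K_{2m})\subset K_m$. So the ninth iterate $d^9$ is defined on $K_{512}$, and
\begin{equation}\label{dec} d^9(a^{512})=a,\qquad d^9(b_{512i})=b_i,\qquad d^9(b_i)=1\ \mbox{ if }512\nmid i.\end{equation}

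\begin{Lem}\label{gate} There is a homomorphism $\tau:K_2\ra F$ such that $\rho^G\circ\tau=\rho$ and $\delta\circ\tau=\rho\circ d$ on $K_2$.
\end{Lem}

\begin{proof} Define $\tau$ by $\tau(a^2)=b^{-1}$, $\tau(b_0)=(ab^{-1})^2$ and $\tau(b_1)=a^{-2}$. Multiplying out the matrices gives
\[ GA^2G^{-1}=B^{-1},\qquad GBG^{-1}=\mat5{-4}4{-3}=(AB^{-1})^2,\qquad G(ABA^{-1})G^{-1}=A^{-2}.\]
This is the first identity. The second one follows from
\[ \delta(b^{-1})=A,\qquad \delta(ab^{-1})^2=(JA)^2=\mat1011^2=B,\qquad J^2=-I.\qedhere\]
\end{proof}

\begin{Lem}\label{factor} There is an endomorphism $\iota$ of $F$ such that $\iota(K_{512})\subset K_{512}$, the representation $\rho\circ\iota$ is irreducible, and
\[ \chi\circ d^9\circ\iota=\rho\circ\theta\quad\mbox{on }K_{512}.\]
\end{Lem}

\begin{proof} For $0\leq j<512$ write $\theta(b_j)=\theta_j(a,b)$ as a word in $a$ and $b$. Define
\[ \iota(a)=a^3,\qquad \iota(b)=\prod_{j=0}^{511}\theta_j\bigl(b_{-3j},\,b_{512-3j}^{-1}\bigr).\]
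Since $|\iota(b)|_a=0$, we have $\iota(K_{512})\subset K_{512}$. We check the identity on the free generators of $K_{512}$. For $0\leq i<512$ we have
\[ \iota(b_i)=a^{3i}\iota(b)a^{-3i}=\prod_{j=0}^{511}\theta_j\bigl(b_{3(i-j)},\,b_{512+3(i-j)}^{-1}\bigr).\]
By (\ref{dec}) the map $d^9$ kills every factor with $j\neq i$, so $d^9(\iota(b_i))=\theta_i(b_0,b_1^{-1})$. Now $\chi(b_0)=A$ and $\chi(b_1)=RAR^{-1}=B^{-1}$. Hence $\chi(d^9(\iota(b_i)))=\theta_i(A,B)=\rho(\theta(b_i))$. For the remaining generator we find $\chi(d^9(\iota(a^{512})))=R^3=-I$. This is trivial in $\PGL_2$, in agreement with $\theta(a^{512})=1$.

Since $\theta$ is non-trivial, the identity shows that $\iota(b)\neq1$. As $|\iota(b)|_a=0$, the element $\iota(b)$ is not a power of $a$. The only fixed point of $\rho(\iota(a))=A^3$ is $\infty$, and the stabilizer of $\infty$ in $\rho(F)$ is generated by $A$. So $\rho\circ\iota$ is irreducible.
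\end{proof}

\section{Proof of the main results}\label{sproof}
We apply the construction of Section~\ref{sblow} to the representations in Table~\ref{tabrep}. All of them are irreducible, and every $\alpha_i$ is injective.

\begin{table}[hbtp]
\[\begin{array}{c|cccc}
i & 1 & 2 & 3,\dots,11 & 12\\ \hline
\alpha_i & \eta & \rho & \rho^G & \rho\\
\beta_i & \eta & \rho\circ\iota & \delta & \chi
\end{array}\]
\caption{The types of the twelve surfaces}\label{tabrep}
\end{table}

\begin{proof}[Proof of Theorem~\ref{main}] Let $\xi_n$ and $\mathcal H$ be as in Proposition~\ref{equalizer}. Let $M_n\in\SL_2(\Z)$ be the matrix obtained by substituting $A$ and $B$ for $a$ and $b$ in $\xi_n$, so that $M_n$ represents $\rho(\xi_n)$. By Proposition~\ref{aut}, $\Aut(X_{M_n})$ is the group of solutions $(g_1,\dots,g_{12})\in W^{12}$ of (\ref{cycle}).

The homomorphisms $\beta_1$ and $\alpha_3,\dots,\alpha_{12}$ are injective on $W$, by Lemma~\ref{ext}. So a solution is determined by $g_2$. The first equation reads $\eta(g_1)=\rho(g_2)$, and it can be solved for $g_1$ exactly when $g_2\in\Lambda$. Hence $(g_i)\mapsto g_2$ identifies $\Aut(X_{M_n})$ with a subgroup $\mathcal A_n$ of $\Lambda$. By Lemma~\ref{torsion} the group $\mathcal A_n$ is contained in $F$, so it is free.

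Let $\gamma\in\Lambda\cap K_{512}$, and put $g_2=\gamma$. Then $\beta_2(g_2)=\rho(\iota(\gamma))$ with $\iota(\gamma)\in K_{512}$. Applying Lemma~\ref{gate} nine times, we see that the equations with $2\leq i\leq 11$ have the unique solution
\[ g_{3+j}=\tau\bigl(d^j(\iota(\gamma))\bigr)\quad(0\leq j\leq8),\qquad g_{12}=d^9(\iota(\gamma)).\]
By Lemma~\ref{factor} we have $\beta_{12}(g_{12})=\rho(\theta(\gamma))$. Moreover $\alpha_1(g_1)=\eta(g_1)=\rho(\gamma)$. The last equation of (\ref{cycle}) therefore becomes $\rho(\xi_n\theta(\gamma))=\rho(\gamma\xi_n)$, which says that $\gamma\in E_n$. We conclude that
\[ \mathcal A_n\cap K_{512}=\Lambda\cap E_n.\]
This group has finite index both in $\mathcal A_n$ and in $E_n$.

Suppose that $n\notin\mathcal H$. Then $E_n$ is trivial, so $\mathcal A_n$ is a finite free group, hence trivial.

Suppose that $n\in\mathcal H$. Then $\mathcal A_n$ is a free group with an infinite cyclic subgroup of finite index, hence it is infinite cyclic. Some power of its generator is a non-trivial element of $E_n$. So the exponent sums of the generator have positive product. By Lemma~\ref{entropy} the generator acts with spectral radius greater than $1$ on $NS(S_2)$. The projection $X_{M_n}\ra S_2$ is equivariant and induces an injection on $H^2$. Hence the corresponding automorphism of $X_{M_n}$ has positive entropy.
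\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}] The twelve surfaces, with projective embeddings and with parametrizations of the curves $C_i$ and $C_i'$, form a finite amount of data which does not depend on $n$. From these data and $M_n$ one computes equations for $Z\cup Z'$ and for the blow-up $X_{M_n}$ by elimination. By Theorem~\ref{main}, each of the three properties holds for $X_{M_n}$ if and only if $n\in\mathcal H$. An algorithm for any of them would therefore decide membership in $\mathcal H$. This settles the case $N=24$.

For $N>24$ fix $N-24$ smooth projective curves of distinct genera at least $3$, each without non-trivial automorphisms, and let $T$ be their product. Then $\Aut(T)$ is trivial. Since $X_{M_n}$ is simply connected, $T$ is the image of the Albanese map of $X_{M_n}\times T$. So every automorphism of this product commutes with the projection to $T$, and is given by a morphism from $T$ to the automorphism group scheme of $X_{M_n}$. This group scheme is discrete by Theorem~\ref{main}, so the morphism is constant. Hence $\Aut(X_{M_n}\times T)=\Aut(X_{M_n})$, and the same argument applies to the varieties $X_{M_n}\times T$.
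\end{proof}

\end{document}
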